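# Infinite dimensional invariant tori for the Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic one dimensional Vlasov–Poisson system has non-resonant invariant tori of infinite dimension arbitrarily close to any homogeneous equilibrium, including the Maxwellian. The distance is measured in $W^{s,p}$ for any $s<1+1/p$, a range which for $p=2$ is optimal up to the endpoint. The solutions on these tori are almost periodic in time and are not quasi-periodic. They have a positive Lipschitz distribution function and a smooth electric field, which is a nonlinear superposition of infinitely many waves with rationally independent speeds. The equation contains no external parameter. The waves are added one at a time by a Nash–Moser scheme. The main ingredient is an inversion of the linearized operator under a smallness condition that does not depend on the number of waves.

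## 1 Introduction

### 1.1 Undamped plasma waves and main result

Electrons moving in a fixed neutralizing background are described by

$$
\partial_tf+v\,\partial_xf-\partial_x\varphi\,\partial_vf=0,\qquad \partial_x^2\varphi=1-\int_{\mathbb R}f\,dv,\qquad (t,x,v)\in\mathbb R\times\mathbb T\times\mathbb R, \tag{1.1}
$$

where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Every probability density $f_0(v)$ is an equilibrium. Near a stable one, very regular perturbations are Landau damped [MV]. Rougher perturbations need not be: Lin and Zeng [LZ] found traveling waves in every $W^{s,p}$ neighborhood of $f_0$ when $s<1+1/p$.

Franzoi and Roulley [FR] recently obtained the first quasi-periodic solutions of (1.1). They are indicator functions of strips, close to a flat strip, and they exist for most values of its width. Two questions follow. Does such recurrent motion exist for continuous distributions, near the equilibria for which Landau damping is expected? And can it involve infinitely many frequencies? We answer both. The torus $\mathbb T^{\mathbb N}$ carries the product topology.

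**Theorem 1.1 (Almost periodic plasma waves).** *Let $1<p<\infty$ and $0\le s<1+1/p$. Let $f_0\in W^{s,p}(\mathbb R)$ satisfy $f_0\ge0$, $\int f_0=1$ and $\int v^2f_0<\infty$. Fix $\varepsilon>0$, $N\geq1$ and $c_1^*,\dots,c_N^*\in\mathbb R$.*

*There exist rationally independent speeds $(c_i)_{i\ge1}$ with $|c_i-c_i^*|<\varepsilon$ for $i\le N$, amplitudes $a_i>0$, and continuous functions $U:\mathbb T^{\mathbb N}\to\mathbb R$ and $F:\mathbb T^{\mathbb N}\times\mathbb R\to(0,\infty)$ such that, for every $\theta\in\mathbb T^{\mathbb N}$,*

$$
f^\theta(t,x,v)=F\big((\theta_i+x-c_it)_{i\ge1},v\big),\qquad \varphi^\theta(t,x)=U\big((\theta_i+x-c_it)_{i\ge1}\big)
$$

*solves (1.1). Moreover:*

1. *$f^\theta$ is Lipschitz in $(x,v)$, uniformly in $t$, and $\varphi^\theta$ is smooth with bounded derivatives.*
2. *For all $t\in\mathbb R$,*
$$
\|f^\theta(t)-f_0\|_{W^{s,p}(\mathbb T\times\mathbb R)}+\iint(1+v^2)|f^\theta(t)-f_0|\,dx\,dv<\varepsilon .
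$$
3. *Every wave is present with amplitude close to $a_i$:*
$$
\sum_{i\ge1}\big\|a_i^{-1}\partial_{\theta_i}U+\sin\theta_i\big\|_{L^\infty}\le\varepsilon .
$$
4. *The map $\theta\mapsto f^\theta(0)$ is a homeomorphism from $\mathbb T^{\mathbb N}$ onto an invariant subset of $W^{s,p}$, in which every orbit is dense. The solutions are almost periodic in $W^{s,p}$ and are not quasi-periodic.*

Some comments are in order.

1. **The regularity is sharp.** If $s>3/2$ and $f_0\in H^s$ is Penrose stable, a solution that stays close enough to $f_0$ in $H^s$ for all $t\in\mathbb R$ has zero electric field [LZ, Theorem 3]. Thus $3/2$ separates the neighborhoods of the Maxwellian that contain infinite dimensional tori from those that contain no nontrivial invariant set of fields.
2. **No parameter is excluded.** The equilibrium is arbitrary and need not be stable. By scaling, so is the spatial period.
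3. **The result is not a limit of a finite dimensional KAM theorem.** The smallness threshold in such a theorem deteriorates with the number of frequencies. Here the first amplitudes stay fixed while infinitely many waves, each with its own dense family of resonances, are added.
4. **Limitations.** All the waves have wave number one. For $i>N$ the speeds grow and the amplitudes decay very fast. We claim no stability, and we do not construct almost periodic solutions within the single-strip class of [FR].

### 1.2 Literature discussion

**Undamped waves.** Traveling waves for (1.1) go back to Bernstein, Greene and Kruskal [BGK]. Buchanan and Dorning [BD] proposed a formal superposition principle for small waves, and simulations of nonlinear Landau damping display such states [M]. The closest rigorous results are [LZ] and [FR]. From [LZ] we take the idea of changing the dispersion relation by a narrow modification of the equilibrium. As in [FR], we describe $f$ through graphs transported by a forced Burgers equation. Making a transported quantity constant across resonances is an old idea in magnetohydrostatics [Gr, BL].

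**Infinite dimensional tori.** Early constructions for PDEs use external parameters [P, Bo], or a forcing term in the quasi-linear case [CMP]. Bernier, Grébert and Robert [BGR] removed the parameters for nonlinear Schrödinger equations on the circle. Further results of this kind have appeared for Schrödinger [BP], modified KdV [WY] and Benjamin–Ono equations [H]. Infinite particle systems are treated in [DFP], and explicit tori for the Euler equations are built by gluing in [FM]. In the dispersive examples the unperturbed spectrum is discrete, whereas the linearization of (1.1) at a Maxwellian has continuous spectrum on the whole imaginary axis. We know of no earlier infinite dimensional torus for the Vlasov–Poisson system. We add one frequency at a time, as in [P, BGR], and let the frequencies grow rapidly, as in [CP].

### 1.3 Ideas of the proof

**Invariant graphs.** The level sets of $f$ will be KAM graphs of the particle dynamics, labeled by their mean velocity $y$ in a Cantor set $K$. Between these graphs $f$ is constant. It is therefore determined by the potential and by a weight $\mu(y)$ supported in $K$.

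**Tuning the dielectric function.** At zero amplitude, a mode with wave number $k$ and phase velocity $v$ has the symbol $H(v)-k^2$, where $H$ is the Hilbert transform of $\mu$. In Section 2 we make $H$ small at all resonant velocities, except in one narrow window around each $c_i$, where $H-1$ has a nondegenerate zero. A velocity averaging estimate then shows that the nonlinear corrections are relatively bounded, with a constant independent of the number of waves.

**Small divisors in the windows.** These cannot be tuned away, because they come from the invariance under shifts of each phase $\theta_i$. We use that invariance to factor them out, in the spirit of [LM, BB]. What remains is inverted by a Neumann series (Section 4).

**Adding a wave.** A new wave requires new gaps in $K$, and cutting them perturbs the previous solution by much more than the Nash–Moser scheme tolerates. We first correct this error to arbitrary order in the inverse of the new speed, and only then run the scheme (Section 5).

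## 2 Staircase equilibria

Fix $s'$ with $\max(1,s)<s'<1+1/p$, and $\delta\in(0,\frac1{100})$ with $4\delta<1+1/p-s'$. Write $\langle v\rangle=(1+v^2)^{1/2}$. After mollifying, truncating, adding a small multiple of $\langle v\rangle^{-4}$ and normalizing, we may assume that $f_0$ is smooth, positive, and a multiple of $\langle v\rangle^{-4}$ for large $|v|$.

Throughout, $C$ denotes a constant independent of the number of waves and of the scales $\eta_j$ below.

### 2.1 Resonances and scales

A function on $\mathbb T^d$ is viewed as a function of $(t,x)$ through $\theta_i=x-c_it$. Thus $\partial_x=\sum\partial_{\theta_i}$ and $\partial_t=-\sum c_i\partial_{\theta_i}$. For $\ell\in\mathbb Z^d$ put

$$
|\ell|=\sum|\ell_i|,\qquad k_\ell=\sum\ell_i,\qquad\omega_\ell=\sum c_i\ell_i,\qquad v_\ell=\omega_\ell/k_\ell\quad(k_\ell\ne0).
$$

The speeds will be rationally independent and satisfy

$$
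|\omega_m|\ge\gamma_d|m|^{-d-1}\qquad\text{for }m\in\mathbb Z^d\setminus\{0\}\text{ with }k_m=0. \tag{2.1}
$$

Choose such $c_1,\dots,c_N$ within $\varepsilon/2$ of $c^*_1,\dots,c_N^*$. By the usual measure estimate, given $c_1,\dots,c_d$ there is $\gamma_{d+1}>0$ such that *every* unit interval contains an admissible $c_{d+1}$.

Let $\eta_0$ be small, $\eta_{j+1}=\eta_j^{7/\delta}$ and $g_j=\eta_j^{1+\delta}$. Wave $i$ is inserted at a stage $j_i$, where $0=j_1=\dots=j_N<j_{N+1}<\cdots$. Put

$$
r_i=g_{j_i}^{1+\delta},\qquad\text{and for }i>N,\qquad R_i=\eta_{j_i}^{-1/10},\quad c_i\in[R_i,R_i+1].
$$

Then $R_i^{-11}\le r_i\le R_i^{-10}$ for $i>N$.

Fix a smooth $\beta$ supported in $\{\frac12\le|t|\le1\}$ with $\int\beta=\int\beta t^{-3}=0$ and $\int\beta t^{-1}=\int\beta t^{-2}=1$. Let $H_\beta(v)=\int\beta(t)(t-v)^{-1}dt$. Fix $\kappa,\lambda_*\in(0,\frac18)$ such that, for $|\lambda|\le\lambda_*$, the function $\mathsf h=(1+\lambda)H_\beta$ satisfies

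$$
|\mathsf h-1|+|\mathsf h'-1|+|\mathsf h''|\le\tfrac1{100}\quad\text{on }[-2\kappa,2\kappa]. \tag{2.2}
$$

### 2.2 Construction of the weights

**Lemma 2.1.** *Let $\eta_0$ be small enough, and let each $j_i$, $i>N$, be large enough in terms of the previous choices. For every $d\ge N$ there are a closed set $K_d$, intervals $I_i=[c_i-w_i,c_i+w_i]$ with $\kappa r_i\le w_i\le2\kappa r_i$, and a function $\mu=\mu^d_\lambda$, affine in $\lambda\in[-1,1]^d$, with the following properties.*

*(i) $\mu$ is supported in $K_d$, $K_{d+1}\subset K_d$, and $|\mathbb R\setminus K_d|<1$. For some $\tau$ depending only on $d$ and $\delta$,*
$$
\operatorname{dist}(v_\ell,K_d)\ge\kappa r_d|\ell|^{-\tau}\qquad(\ell\in\mathbb Z^d,\ k_\ell\ne0).
$$

*(ii) $\int\mu=0$, $\ \|\mu\|_{L^\infty}+\int\langle y\rangle^2|\mu|\le C$, and $\|\mu^{d+1}-\mu^d\|_{L^1}\le R_{d+1}^{-1}$.*

*(iii) Let $H(v)=\int\mu(y)(y-v)^{-1}dy$. If $v_\ell\notin\bigcup I_i$, then $|H(v_\ell)|\le C\eta_0^{\delta/2}$. The $I_i$ are disjoint, and on $I_i$*
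$$
H(v)=(1+\lambda_i)H_\beta\Big(\frac{v-c_i}{r_i}\Big)+H_i^\flat(v),\qquad\sum_{n\le2}r_i^n|\partial_v^nH^\flat_i|\le C\eta_{j_i}^{\delta/2}.
$$

*(iv) The profile $\bar f(v)=\int_{-\infty}^v\mu$ satisfies $\frac12f_0\le\bar f\le2f_0$ and*
$$
\|\bar f-f_0\|_{W^{s',p}}+\|\langle v\rangle^2(\bar f-f_0)\|_{L^1}\le C\eta_0^\delta .
$$

*Proof.* **Scheduling.** The *level* of $\ell$ is the least $n\ge N$ with $\ell\in\mathbb Z^n$. Let $j(\ell)$ be the least $j\ge j_n$ with $|\ell|\le\eta_j^{-\delta/4n^2}$, and set $P_j=\{v_\ell:\ell\in\mathbb Z^d,\ j(\ell)=j\}$. Then

$$
\#P_j\le\eta_j^{-\delta},\qquad P_j\subset[-\eta_j^{-1/9},\eta_j^{-1/9}].
$$

The speed $c_i$ belongs to $P_{j_i}$. It is at distance at least $\eta_{j_i}^\delta$ from all other points scheduled up to stage $j_i$. For points of the same level this follows from (2.1) and $v_\ell-c_i=\omega_{\ell-k_\ell e_i}/k_\ell$. Points of lower level have size $O(\eta_{j_i}^{-\delta})\ll R_i$.

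Let $K_d$ be the complement of the open intervals of center $v_\ell$ and radius $\kappa g_{j(\ell)}^{1+\delta}$, $\ell\in\mathbb Z^d$. If $j(\ell)\le j_d$, this radius is at least $\kappa r_d$. Otherwise $|\ell|>\eta_{j(\ell)-1}^{-\delta/4d^2}$. This gives the assertions on $K_d$ in (i).

We construct smooth functions $\mu_j$ of mean zero and increasing finite unions of closed intervals $Z_j$, starting from $\mu_{-1}=f_0'$ and $Z_{-1}=\varnothing$. Let $G_j(z)=\int\mu_j(y)(y-z)^{-1}dy$ on the closed upper half plane, so that $\operatorname{Im}G_j=\pi\mu_j$ on $\mathbb R$. We maintain

$$
\|\mu_j\|_{H^2}\le\eta_{j+1}^{-\delta},\qquad|G_j|\le C,\qquad\mu_j=0\text{ within distance }\eta_j^2\text{ of }Z_j .
$$

At stage $j$ we drop the indices and put $\rho=\eta^{1/8}$.

**Step 1: enlarging $Z$.** By the pigeonhole principle there is $e\in[2\rho,\eta^{1/9}]$ such that $|\operatorname{dist}(c,Z)-e|\ge\rho$ for all $c\in P$. Let $Z^+=Z+[-e,e]$; the function $\mu$ still vanishes near $Z^+$. Each point of $P$ either has its $\rho$-neighborhood inside $Z^+$, or is at distance at least $\rho$ from $Z^+$. Let $P'$ be the set of points of the second kind.

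**Step 2: a peak function.** Set

$$
\psi(z)=\sum_{c\in P'}\frac{\mathrm i\eta}{z-c+\mathrm ig},\qquad\Theta=\frac1{1+\psi},\qquad\tilde\mu=\frac1\pi\operatorname{Im}(G\Theta).
$$

Since $\operatorname{Re}\psi\ge0$, we have $|\Theta|\le1$, and $G\Theta$ is the Cauchy transform of $\tilde\mu$. Within $4g$ of $P'$ we have $|\Theta|\le17\eta^\delta$. At distance at least $\eta^{1/2}$ from $P'$ we have $|1-\Theta|\le\eta^{1/2-\delta}$.

Take smooth cut-offs as follows: $\chi_1$ vanishes within $2g$ of $P'$ and equals $1$ beyond $4g$; $\chi_2$ equals $1$ within $\eta^{1/2}$ of $P'$ and vanishes beyond $2\eta^{1/2}$. Put

$$
\hat\mu=\chi_1\big(\mu+\chi_2(\tilde\mu-\mu)\big).
$$

The difference $\hat\mu-\tilde\mu=(\chi_1-1)\tilde\mu+(1-\chi_2)(\mu-\tilde\mu)$ is $O(\eta^\delta)$ in $L^\infty\cap L^2$ and $O(\eta^{-6})$ in $H^2$. Its Cauchy transform is therefore $O(\eta^\delta|\log\eta|)$. Also, with $\Sigma(y)=\sum_{c\in P'}\min(1,\eta/|y-c|)$,

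$$
|\hat\mu-\mu|\le C\Sigma,\qquad|\partial_y(\hat\mu-\mu)|\le C\eta^{-1-2\delta}\Sigma . \tag{2.3}
$$

To restore the mean, subtract $(\int\hat\mu)\chi_3$. Here $\chi_3$ has integral one, is supported in $[0,1]$ at distance at least $\rho$ from $Z^+\cup P$, and satisfies $|\chi_3^{(n)}|\le C\rho^{-n}$. By (2.3), $|\int\hat\mu|\le\eta^{1-2\delta}$.

After these operations $\sup|G|$ has grown by at most $\eta^{\delta/2}$. Within $2g$ of $P'$ the new weight vanishes and $|G|\le\eta^{\delta/2}$. Let $Z_j=Z^+\cup(P'+[-g,g])$.

**Step 3: inserting a wave.** If $j=j_i$, then $c_i\in P'$. Add $(1+\lambda_i)\beta((y-c_i)/r_i)$ to the weight, and replace $[c_i-g,c_i+g]$ in $Z_j$ by $[c_i-\kappa r_i,c_i+\kappa r_i]$. The Cauchy transform of the added term is bounded, and it is $O(r_i/g)=O(\eta^\delta)$ at distance at least $g$ from $c_i$. So $\sup|G|$ increases at most to $\max(\sup|G|,C)+C\eta^{\delta/2}$, and the three properties persist.

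**Conclusion.** The change made at stage $j$ has mean zero and is supported in $|y|\le2\eta_j^{-1/9}$. By (2.3) and interpolation, its $L^1$ norm is $O(\eta_j^{1-2\delta})$ and its $W^{s'-1,p}$ norm is $O(\eta_j^{\delta})$. Hence $\mu=\lim\mu_j$ exists and satisfies (ii) and (iv). For the last bound in (ii), note that the constructions for $d$ and $d+1$ agree before stage $j_{d+1}$. The limit vanishes on $\bigcup Z_j\supset\mathbb R\setminus K_d$. Every operation is affine in $\lambda$.

Let $I_i$ be the closure of the union of the successive enlargements of $[c_i-\kappa r_i,c_i+\kappa r_i]$. An interval created at stage $j$ is enlarged by less than $\eta_j^2$ in total. The change made at a later stage $j'$ stays at distance at least $\eta_{j'}^{1/8}/4$ from all these enlargements. There it alters $H$, $H'$ and $H''$ by $O(\eta_{j'}^{1/2})$. Finally, just before Step 3 the weight is bounded and vanishes within $2g$ of $c_i$, so $\partial_v^nH=O(g^{-n})$ near $c_i$ for $n=1,2$. This proves (iii). ∎

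## 3 Reformulation with invariant graphs

Fix $d$ and write $K=K_d$. Let $(\cdot,\cdot)$ be the normalized $L^2(\mathbb T^d)$ product and $\|\cdot\|_n$ the $H^n$ norm. Let $\Pi$ be the projection on the modes with $k_\ell\ne0$. A *time function* is one annihilated by $\Pi$.

For $y\in K$ put $D=\partial_t+y\partial_x$. It is invertible on functions of mean zero, by (2.1) and Lemma 2.1(i). The operator $D^{-1}\partial_x$ has symbol $(y-v_\ell)^{-1}$ when $k_\ell\neq0$, and zero otherwise.

The unknown is $\mathfrak u=(U,h)$. Here $U=\Pi U$ is even on $\mathbb T^d$, and $h=(h_y)_{y\in K}$ is a family of odd functions. Set

$$
\mathcal Bu(\theta)=u\big(\theta+h_y(\theta)(1,\dots,1)\big),\qquad J=1+\partial_xh,\qquad\mathcal B^*g=\mathcal B^{-1}(g/J).
$$

The operators $\mathcal B$ and $\mathcal B^*$ are adjoint, and they commute with multiplication by time functions. Define $\mathscr F(\mathfrak u,\lambda)=(\mathcal E,\mathcal F)$ by

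$$
\mathcal E=D^2h+\mathcal B\partial_xU,\qquad\mathcal F=\partial_x^2U-\Pi\int\mu_\lambda\,\mathcal B^{-1}Dh\,dy. \tag{3.1}
$$

Suppose $\mathscr F=0$. Then $V_y=y+\mathcal B^{-1}Dh$ solves $\partial_tV+V\partial_xV+\partial_xU=0$. In particular its average in $x$ is constant. Consequently

$$
f(\theta,v)=\int\mu(y)\,\mathbf 1_{\{v>V_y(\theta)\}}\,dy \tag{3.2}
$$

solves the Vlasov equation with potential $U$. Its density $\varrho=-\int\mu V_y\,dy$ satisfies $\partial_x^2U=(\varrho,1)-\varrho$. This is (1.1) with ion density $(\varrho,1)$, which will be normalized at the end.

**Norms.** Families are taken in the Whitney class $C^{1,1}(K)$ and extended to $y\in\mathbb R$ as in Appendix A.1. Put

$$
|g|_n=\|\langle y\rangle g\|_{C^{1,1}(K;H^n)},\qquad|g|_\sharp=\|\langle y\rangle g\|_{C^{1,1}(K;C^3_x)},
$$

where $C_x^3$ is the supremum norm of the $x$-derivatives of order at most three. We use

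$$
\|\mathfrak u\|_n=\|U\|_n+|h|_n+|Dh|_n+|D^2h+\partial_xU|_n,\qquad\|(e,g)\|_n=|e|_n+\|g\|_n .
$$

Given normalizing amplitudes $a_i>0$, set

$$
\Phi_i=a_i^{-1}\partial_{\theta_i}U,\qquad\mathfrak m_n=1+\|\mathfrak u\|_n+\sum_i\|\Phi_i\|_n .
$$

The letter $\sigma$ denotes a loss of derivatives depending only on $d$ and $\delta$. The number $M\ge2$ bounds $r_d^{-1}$, $\gamma_d^{-1}$, $|c|$ and $\mathfrak m_\sigma$. The sign $\lesssim$ allows a factor that is a power of $M$, with exponent depending only on $d$, $\delta$ and the Sobolev index.

**Linearization.** Write the variation of $h$ as $J\zeta$. Using $\partial_x\mathcal E=D^2J+J\mathcal B\partial_x^2U$ and $\partial_x\mathcal B=J\mathcal B\partial_x$, one finds

$$
\begin{aligned}
J\,\mathrm d\mathcal E[u,J\zeta]&=D(J^2D\zeta)+\partial_x\mathcal Bu+J\zeta\,\partial_x\mathcal E,\\
\mathrm d\mathcal F[u,J\zeta]&=\partial_x^2u-\Pi\int\mu\,\mathcal B^*(J^2D\zeta)\,dy .
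\end{aligned} \tag{3.3}
$$

The first line is the identity of Levi and Moser [LM]. Let $\mathcal Pg=g-(J^{-2},g)/(J^{-2},1)$. For $e$ odd and $u$ even, define

$$
\zeta[u,e]=D^{-1}J^{-2}\mathcal PD^{-1}(Je-\partial_x\mathcal Bu).
$$

Then

$$
\mathrm d\mathscr F[u,J\zeta]=\Big(e+\zeta\partial_x\mathcal E,\ Lu-\Pi\int\mu\,\mathcal B^*\mathcal PD^{-1}(Je)\,dy\Big), \tag{3.4}
$$

where

$$
Lu=\partial_x^2u+Tu-\int\mu\,(u,\pi_y)\,n_y\,dy,\qquad T=\Pi\int\mu\,\mathcal B^*D^{-1}\partial_x\mathcal B\,dy,
$$

$$
\pi_y=\frac{\mathcal B^*D^{-1}\partial_xJ^{-2}}{(J^{-2},1)},\qquad n_y=\Pi\mathcal B^*1 .
$$

The map $(u,e)\mapsto(u,J\zeta)$ is tame in our norms. For the term $D^2(J\zeta)+\partial_xu$, this is read off from the first component of (3.4). At $h=0$ the operator $L$ has symbol $H(v_\ell)-k_\ell^2$.

## 4 Inversion of the linearized operator

### 4.1 A velocity averaging estimate

Let $\alpha=1/100$.

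**Lemma 4.1.** *For a Banach valued function $\psi$ on $K$, for $\mathsf t\in\{0,1\}$ and $k_\ell\ne0$,*

$$
\Big\|\int\frac{\mu(y)\psi(y)}{y-v_\ell}\,dy\Big\|\le C\langle v_\ell\rangle^{-\mathsf t}\,\|\langle y\rangle^{\mathsf t}\psi\|_{C^\alpha(K)} .
$$

*Proof.* Let $y_\ell$ be a point of $K$ closest to $v_\ell$. Then $|y_\ell-v_\ell|\le1$, and $|y-y_\ell|\le2|y-v_\ell|$ on $K$. The constant $\psi(y_\ell)$ contributes $H(v_\ell)\psi(y_\ell)$, and $|H(v_\ell)|\le C$.

Up to the right-hand side of the claim, $\psi(y)-\psi(y_\ell)$ is bounded by $|y-v_\ell|^\alpha$ when $|y-v_\ell|\le1$, and by $|y-v_\ell|$ otherwise. We conclude using $\mu\in L^1\cap L^\infty$. ∎

For a family $z=\sum z_\ell(y)e^{\mathrm i\ell\cdot\theta}$, let $\|z\|_{[\mathsf t]}$ and $\|z\|_{[\mathsf t],1}$ be the $\ell^2$ and $\ell^1$ norms of the sequence $\|\langle y\rangle^{\mathsf t}z_\ell\|_{C^\alpha(K)}$. Lemma 4.1 and Young's inequality give

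$$
\mathcal H(z,z'):=\int\mu\,(D^{-1}\partial_xz,z')\,dy,\qquad|\mathcal H(z,z')|\le C\|z\|_{[-\mathsf t]}\|z'\|_{[\mathsf t]}, \tag{4.1}
$$

$$
\|zz'\|_{[\mathsf t]}\le C\|z\|_{[\mathsf t],1}\|z'\|_{[0]}\qquad(|\mathsf t|\le\tfrac14).
$$

**Lemma 4.2.** *If $|h|_\sharp$ is small and $w=\Pi w$, then*

$$
\|\mathcal Bw-w\|_{[1/4]}\le C|h|_\sharp\|\partial_xw\|_0,\qquad\|\mathcal Bw\|_{[0]}\le C\|w\|_0^{1/4}\|\partial_xw\|_0^{3/4}.
$$

*Proof.* Put $z=\mathcal Bw-w$. For $y\in[n,n+2]$,

$$
\|z\|_0+\|\partial_yz\|_0\le C|h|_\sharp\langle n\rangle^{-1}\|\partial_xw\|_0,\qquad\|z\|_0\le C\|w\|_0 .
$$

On this interval apply $\|z_\ell\|_{C^\alpha}\le C\|z_\ell\|_{L^2}^{1/4}\|z_\ell\|_{H^1}^{3/4}$, and sum the squares over $\ell$ and $n$. In both estimates the series in $n$ is $\sum\langle n\rangle^{-3/2}$. ∎

### 4.2 Factoring out the small divisors

Let $\mathcal W_i$ be the space of real time functions with spectrum in $\{m\neq0:|\omega_m|\le w_i\}$. The *window modes* are those with $|k_\ell|=1$ and $v_\ell\in\bigcup I_i$. They span the functions

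$$
\sum_i(Y_i\cos\theta_i+\Xi_i\sin\theta_i),\qquad Y_i,\Xi_i\in\mathcal W_i\oplus\mathbb R .
$$

We replace $\sin\theta_i$ by $\Phi_i$, the generator of the $i$-th phase shift. Set

$$
P_i=D^{-1}\mathcal B\Phi_i,\qquad q_i=r_i\Pi P_i,\qquad q_i^0=\frac{r_i\cos\theta_i}{y-c_i}.
$$

Consider vectors $Z=(w^\perp,(Y_i,X_i,\nu_i)_{i\le d})$, where $w^\perp=\Pi w^\perp$ has no window mode, $Y_i,X_i\in\mathcal W_i$ and $\nu_i\in\mathbb R$. Their norm is

$$
\|Z\|_n^2=\|\partial_xw^\perp\|_n^2+\sum_i\big(\|Y_i\|_n^2+\|X_i\|_n^2+\nu_i^2\big).
$$

To $Z$ we associate

$$
w=w^\perp+\sum Y_i\cos\theta_i,\quad\xi_i=r_i\partial_t^{-1}X_i,\quad u=w+\sum\xi_i\Phi_i,\quad z=\mathcal Bw-\sum X_iq_i .
$$

For a test vector $Z'$ we use the same formulas with $Y_i'+\nu_i'$ in place of $Y_i'$. Define

$$
\mathcal Q(Z,Z')=-(\partial_xw,\partial_xw')+\mathcal H(z,z')-\int\mu\,(u,\pi_y)(u',n_y)\,dy-\sum_i\nu_i(\cos\theta_i,u').
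$$

**Lemma 4.3.** *For smooth $Z$ and $Z'$,*

$$
\Big|\Big(Lu-\sum\nu_i\cos\theta_i,u'\Big)-\mathcal Q(Z,Z')\Big|\lesssim\frac{\|\mathscr F\|_\sigma}{\min a_i}\,\|Z\|_\sigma\Big(\|w'\|_0+\sum\|\xi_i'\|_0\Big).
$$

*Proof.* Repeated indices are summed. Up to a time function, $\mathcal Bu=z+D(\xi_iP_i)$. Hence

$$
D^{-1}\partial_x\mathcal Bu=\xi_i\partial_xP_i+D^{-1}\partial_xz .
$$

Pair this with $\mathcal Bu'$. In the second term write $\mathcal Bu'=z'+D(\xi'_jP_j)$ and integrate by parts. Set

$$
\Lambda_i=(\partial_x^2+T)\Phi_i,\qquad\Omega_{ij}=(1-\Pi)\int\mu P_i\partial_xP_j\,dy .
$$

The difference to be estimated is then exactly

$$
(\xi_i\Lambda_i,u')+(w,\xi_j'\Lambda_j)-(\partial_t\xi_i,\xi_j'\Omega_{ij}). \tag{4.2}
$$

By translation invariance, $\mathrm d\mathscr F[\partial_{\theta_i}\mathfrak u]=\partial_{\theta_i}\mathscr F$. Use (3.3) with $\zeta=\partial_{\theta_i}h/(a_iJ)$. The function $J^2D\zeta$ is odd, so it has mean zero, and the first line gives

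$$
J^2D\zeta=-\partial_xP_i+a_i^{-1}D^{-1}\big(J\partial_{\theta_i}\mathcal E-\partial_{\theta_i}h\,\partial_x\mathcal E\big).
$$

The second line now bounds $\Lambda_i$ by $\mathscr F/a_i$, with a finite loss of derivatives.

Finally, $\Omega_{ij}$ is odd and

$$
\partial_t\Omega_{ij}=(1-\Pi)(\Phi_i\Lambda_j-\Phi_j\Lambda_i).
$$

By (2.1) it obeys the same bound as $\Lambda_i$. Inserting these bounds in (4.2) proves the lemma. ∎

### 4.3 Invertibility uniform in the number of waves

Let $\Pi_i$ be the projection on the modes $m\ne0$ with $k_m=0$ and $|\omega_m|\le2\kappa r_i$. Put

$$
\|g\|_{\rm win}=\sum_i\|r_i\partial_t^{-1}\Pi_i(\Phi_ig)\|_0,\qquad\|g\|_\dagger=\|g\|_0+\|g\|_{\rm win}.
$$

Then $|(u,g)|\le C\|Z\|_0\|g\|_\dagger$. We measure the size of $\mathfrak u$ by

$$
\begin{aligned}
\mathfrak n(\mathfrak u)={}&|h|_\sharp+|Dh|_\sharp+\sup_{y\in K}\big(\|\pi_y\|_\dagger+\|n_y\|_\dagger\big)\\
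&+\sum_{i\le d}\Big(\|\cos\theta_i\|_{\rm win}+\|\Phi_i+\sin\theta_i\|_{L^\infty}+\|q_i-q_i^0\|_{[1/4],1}\Big).
\end{aligned}
$$

Where $\mathfrak n$ is small, it is a Lipschitz function of $(\mathfrak u,\Phi)$ in the norm of order $\sigma$, with constant $\lesssim1$.

**Proposition 4.4.** *There is $\varepsilon_*>0$, depending on $\eta_0$ but **not on $d$**, with the following property. Suppose $\mathfrak n(\mathfrak u)\le\varepsilon_*$ and $\max|\lambda_i|\le\lambda_*$. Then for every smooth $g$ there is a unique $Z$ with $\mathcal Q(Z,Z')=(g,u')$ for all $Z'$, and*

$$
\|Z\|_n\lesssim\|g\|_{n+\sigma}+\mathfrak m_{n+\sigma}\|g\|_\sigma .
$$

*If $g$ is even, so is $u$.*

*Proof.* **The model form.** Let $\mathcal Q_0$ be the form obtained for $h=0$ and $\Phi_i=-\sin\theta_i$, for which $z$ becomes $z^0=w-\sum X_iq_i^0$. It is block diagonal in Fourier variables.

- On $w^\perp$ its symbol $H(v_\ell)-k_\ell^2$ has modulus at least $k_\ell^2/2$, by Lemma 2.1(iii).
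- On $\nu_i$ it equals $-\frac12$.
- On the $m$-th Fourier coefficients of $(Y_i,X_i)$ it is given, with $c_\pm=c_i\pm\omega_m$, by
$$
\frac14\sum_\pm\begin{pmatrix}H(c_\pm)-1&-r_iH[c_i,c_\pm]\\-r_iH[c_i,c_\pm]&r_i^2H[c_i,c_i,c_\pm]\end{pmatrix}.
$$

The brackets denote divided differences. By (2.2) and Lemma 2.1(iii), this matrix is within $\frac1{10}$ of $-\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. So $\mathcal Q_0$ has an inverse of norm at most $C$ for $\|\cdot\|_0$.

**The perturbation.** Since $|y-c_i|\ge\kappa r_i$ on $K$,

$$
\|q_i^0\|_{[-1/4],1}\le Cr_i^{-\alpha}\langle c_i\rangle^{-1/4}.
$$

For $i>N$ this is $O(R_i^{-1/8})$, which is summable. Thus $\|z^0\|_{[-1/4]}\le C_0\|Z\|_0$, with $C_0$ depending on $\eta_0$ but not on $d$. Lemma 4.2 gives $\|z-z^0\|_{[1/4]}\le C\mathfrak n\|Z\|_0$.

By (4.1) and the definition of $\mathfrak n$,

$$
|(\mathcal Q-\mathcal Q_0)(Z,Z')|\le CC_0\,\mathfrak n\,\|Z\|_0\|Z'\|_0 .
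$$

A Neumann series inverts $\mathcal Q$, as well as its Fourier truncations and its restriction to $\nu=\nu'=0$. This gives the case $n=0$. Parity follows from uniqueness.

**Higher norms.** It suffices to estimate the solutions of the truncated problems. Let $\partial^{\mathbf n}$ be a $\theta$-derivative of order $n\ge1$, acting on $w^\perp,Y_i,X_i$ and annihilating $\nu$. We claim that, for $\nu'=0$,

$$
\big|\mathcal Q(\partial^{\mathbf n}Z,Z')-(-1)^n\mathcal Q(Z,\partial^{\mathbf n}Z')\big|\lesssim\Big(\|Z\|_{n-1}^{1/4}\|Z\|_n^{3/4}+\mathfrak m_{n+\sigma}\|Z\|_0\Big)\|Z'\|_0 . \tag{4.3}
$$

In the last two terms of $\mathcal Q$, all derivatives can be moved onto the smooth functions $\pi_y$, $n_y$, $\Phi_i$ and $\cos\theta_i$. In the first term the commutator has order $n-1$.

For $\mathcal H$, use

$$
\mathcal B\partial_{\theta_i}=\big(\partial_{\theta_i}-J^{-1}(\partial_{\theta_i}h)\,\partial_x\big)\mathcal B,\qquad\partial_x\mathcal B=J\mathcal B\partial_x,
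$$

and note that derivatives can be integrated by parts in $\mathcal H$. Move every derivative from $Z'$ to $Z$. The difference becomes a sum of terms $\mathcal H(\mathsf mz_1,\mathsf m'z_2)$ of the following form:

- $z_2$ is $\mathcal Bw'$ or $X_i'$, possibly with $w'$ replaced by $Y_i'\cos\theta_i$ or $Y_i'\sin\theta_i$;
- $z_1$ is one of the analogous expressions for $Z$, with $j\le n$ derivatives on $w$, $Y_i$ or $X_i$;
- $\mathsf m,\mathsf m'$ are products of derivatives of $h$, $J^{-1}$ and $q_i$, with $\|\mathsf m\|_{[0],1}\|\mathsf m'\|_{[0],1}\lesssim\mathfrak m_{n-j+\sigma}$.

The case $j=n$ occurs only when one of the derivatives is $\partial_x$, and so never for $X_i$. In that case Lemma 4.2 gives $\|z_1\|_{[0]}\lesssim\|Z\|_{n-1}^{1/4}\|Z\|_n^{3/4}$. The terms with $j<n$ are bounded by $\mathfrak m_{n-j+\sigma}\|Z\|_j\|Z'\|_0$. After increasing $\sigma$ by one, interpolation gives

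$$
\mathfrak m_{n-j+\sigma}\|Z\|_j\lesssim\|Z\|_{n-1}+\mathfrak m_{n+\sigma}\|Z\|_0 .
$$

This proves (4.3).

Finally, $|(g,u(\partial^{\mathbf n}Z'))|\lesssim(\|g\|_{n+\sigma}+\mathfrak m_{n+\sigma}\|g\|_\sigma)\|Z'\|_0$ by (2.1). Apply the case $n=0$ to $\partial^{\mathbf n}Z$. Then absorb the first term of (4.3) using $\|Z\|_{n-1}\le C\|Z\|_n^{1-1/n}\|Z\|_0^{1/n}$ and Young's inequality. ∎

**Corollary 4.5.** *Under the same assumptions there is a linear map $\mathfrak g=(e,g)\mapsto(\mathfrak w,\nu)$, on data with $e$ odd and $g=\Pi g$ even, such that*

$$
\|\mathfrak w\|_n+|\nu|\lesssim\|\mathfrak g\|_{n+\sigma}+\mathfrak m_{n+\sigma}\|\mathfrak g\|_\sigma,
$$

$$
\Big\|\mathrm d\mathscr F[\mathfrak w]-\mathfrak g-\Big(0,\sum\nu_i\cos\theta_i\Big)\Big\|_0\lesssim\frac{\|\mathscr F\|_\sigma}{\min a_i}\|\mathfrak g\|_\sigma .
$$

*For $\mathfrak g=(0,\cos\theta_j)$ one has $\nu=-e_j$. Here we assume $a_i\le1$.*

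*Proof.* Apply Proposition 4.4 to $\tilde g=g+\Pi\int\mu\mathcal B^*\mathcal PD^{-1}(Je)\,dy$, and take $\mathfrak w=(u,J\zeta[u,e])$. By (3.4) it remains to bound

$$
E=Lu-\sum\nu_i\cos\theta_i-\tilde g .
$$

This function is even, so $E=E_1+\sum\Xi_i\sin\theta_i$, where $\Xi_i\in\mathcal W_i$ and $E_1$ has the form of a test function $w'$.

Lemma 4.3 with $u'=E_1$ bounds $\|E_1\|_0$. The choice $u'=\sum\Xi_i\Phi_i$ then bounds the $\Xi_i$, because $\sum\|\Phi_i+\sin\theta_i\|_{L^\infty}\le\varepsilon_*$. The last assertion follows from uniqueness. ∎

## 5 Construction of almost periodic solutions

### 5.1 From approximate to exact solutions

**Proposition 5.1.** *For every $d$ and $m\ge1$ there are $n_*,m_*$ with the following property. Let $M\ge2$ bound $r_d^{-1},\gamma_d^{-1},|c|$, and let $0<a\le\min a_i$. Let $b\mapsto(\mathfrak u(b),\lambda(b))$ be a $C^2$ family of smooth functions, defined for $b\in\mathbb R^d$ with $|b|\le1/M$. Assume that:*

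*(a) $\mathfrak u$, $\lambda$, the $\Phi_i$, and their first two $b$-derivatives have norms of order $n_*$ at most $M$;*

*(b) $\mathfrak n(\mathfrak u(0))\le\varepsilon_*-1/M$ and $\max|\lambda_i(0)|\le\lambda_*-1/M$;*

*(c) $a^{-1}\mathscr F(\mathfrak u(b),\lambda(b))-(0,\sum b_i\cos\theta_i)$ and its first two $b$-derivatives have norms of order $n_*$ at most $M^{-m_*}$.*

*Then $\mathscr F$ has a smooth zero $(\mathfrak u(b)+a\mathfrak v,\lambda(b))$ with $\|\mathfrak v\|_m+|b|\le M^{-m}$. At this zero, $\mathfrak n$ and $\lambda$ differ from their initial values by at most $1/M$, and $\mathrm d_{(\mathfrak u,\lambda)}\mathscr F$ has a right inverse with finite loss of derivatives.*

*Proof.* We apply Lemma A.1 to

$$
\mathscr G(\mathfrak v,b)=a^{-1}\mathscr F(\mathfrak u(b)+a\mathfrak v,\lambda(b))=\mathscr G(0,b)+\int_0^1\mathrm d\mathscr F(\mathfrak u(b)+ta\mathfrak v,\lambda(b))[\mathfrak v]\,dt .
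$$

The second expression shows that (A.1) and (A.2) hold with constants independent of $a$. We work in a ball, for a norm of sufficiently high order, whose radius is a large negative power of $M$. In this ball $\mathfrak n\le\varepsilon_*$, $\mathfrak m_n\lesssim1+\|\mathfrak v\|_{n+1}$, and $\|\mathscr F\|_\sigma/\min a_i\le\|\mathscr G\|_\sigma$.

By (c), $\partial_{b_j}\mathscr G$ is close to $(0,\cos\theta_j)$ in this ball. So the matrix $\big(\nu_i(\partial_{b_j}\mathscr G)\big)$ from Corollary 4.5 is within $\frac12$ of $-\mathrm{Id}$.

Given $\mathfrak g$, choose $\hat b$ such that $\nu(\mathfrak g-\hat b\cdot\partial_b\mathscr G)=0$, and put $\hat{\mathfrak v}=\mathfrak w(\mathfrak g-\hat b\cdot\partial_b\mathscr G)$. The map $\mathfrak g\mapsto(\hat{\mathfrak v},\hat b)$ satisfies (A.3), and Lemma A.1 provides the zero. At the zero this map is an exact right inverse of $\mathrm d\mathscr G$, which yields one for $\mathrm d_{(\mathfrak u,\lambda)}\mathscr F$. ∎

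From now on $\eta_0$ and $\varepsilon_*$ are fixed and small. We prove the following statement by induction on $d\ge N$.

> $(\mathcal S_d)$ With $d$ waves, $\mathscr F$ has a smooth zero $(\mathfrak u_d,\lambda^d)$ at which its differential has a right inverse with finite loss, and
> $$\mathfrak n(\mathfrak u_d)\le(1-2^{-d})\varepsilon_*,\qquad\max_i|\lambda^d_i|\le(1-2^{-d})\lambda_* .$$

**The first $N$ waves.** Take $a_i=a$, $U=a\sum_{i\le N}\cos\theta_i$ and $h=-D^{-2}\partial_xU$. Then

$$
\mathscr F=\Big(0,\ a\sum(H(c_i)-1)\cos\theta_i\Big)+O(a^2),\qquad\mathfrak n=O(a).
$$

By Lemma 2.1(iii), the affine map $\lambda\mapsto(H(c_i)-1)_i$ is $O(\eta_0^{\delta/2})$-close to the identity. Define $\lambda(b)$ by $H(c_i)=1+b_i$. Fix $M$ large and then $a$ small. Proposition 5.1 gives $(\mathcal S_N)$.

### 5.2 Adding one wave

**Proposition 5.2.** *Assume $(\mathcal S_d)$. If $j_{d+1}$ is large enough, then $(\mathcal S_{d+1})$ holds with the same $a_1,\dots,a_d$ and some $a_{d+1}>0$. Moreover, each of the following is at most $2^{-d}$:*

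- *the $C^1(\mathbb T^{d+1})$ norm of $U_{d+1}-U_d$, and the supremum of its $(t,x)$-derivatives of order at most $d$;*
- *$\sup_{K_{d+1}\times\mathbb T^{d+1}}|V^{d+1}-V^d|$;*
- *$\|\mu^{d+1}_{\lambda^{d+1}}-\mu^d_{\lambda^d}\|_{L^1}$.*

*Proof.* Write $R=R_{d+1}$, $r=r_{d+1}$, $\lambda'=\lambda_{d+1}$ and $a=a_{d+1}=R^{-A}$. The integers $A'\gg A\gg1$ are fixed in Step 4, and then $R$ is taken large. In this proof $O(\cdot)$ refers to every Sobolev norm, includes two derivatives in the parameters, and has constants independent of $R$.

**Step 1: correcting the old solution.** We first work on $\mathbb T^d$ and $K_d$, with the new weight $\mu^{d+1}$. By Lemma 2.1(ii), this changes $\mathscr F$ and its derivatives by $O(R^{-1})$.

Let $\mathcal R$ be the right inverse given by $(\mathcal S_d)$. Treat $|\lambda'|\le\lambda_*$ and $|b_1|,\dots,|b_d|\le1$ as parameters. Starting from $(\mathfrak u_d,\lambda^d)$, repeatedly subtract

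$$
\mathcal R\Big(\mathscr F-\Big(0,a\sum_{i\le d}b_i\cos\theta_i\Big)\Big).
$$

All iterates are $O(R^{-1})$-close to the starting point. So each iteration multiplies the error by $O(R^{-1})$, at the price of finitely many derivatives. After $A'$ iterations we obtain $(\mathfrak u^0,\lambda^0)=(\mathfrak u_d,\lambda^d)+O(R^{-1})$ with

$$
\mathscr F(\mathfrak u^0,\lambda^0,\lambda')=\Big(0,a\sum_{i\le d}b_i\cos\theta_i\Big)+O(R^{-A'}). \tag{5.1}
$$

**Step 2: the new linear wave.** Consider $L$ at this point, acting on even functions on $\mathbb T^{d+1}$ with spectrum in $\{\ell_{d+1}=\pm1,\ k_\ell\ne0\}$. It preserves this space and equals $\partial_x^2+T$ on it. Let $T_0$ be the multiplier with symbol $H(v_\ell)$. Then

$$
(T-T_0)w=\Pi\sum_\ell\int\frac{\mu\,\psi_\ell}{y-v_\ell}\,dy,\qquad\psi_\ell=(\mathcal Bw)_\ell\,\mathcal B^*e^{\mathrm i\ell\cdot\theta}-w_\ell\,e^{\mathrm i\ell\cdot\theta}.
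$$

The norms $|h^0|_n$ are bounded independently of $R$. Hence

$$
\|\langle y\rangle\psi_\ell\|_{C^\alpha(K;H^n)}=O\big(|\ell|^{-d-4}\|w\|_{n+\sigma}\big).
$$

When $\ell_{d+1}=\pm1$, either $|\omega_\ell|\ge R/2$ or $R=O(|\ell|)$. Therefore

$$
\langle v_\ell\rangle^{-1}=O(|\ell|^2/R). \tag{5.2}
$$

Lemma 4.1 with $\mathsf t=1$ now gives $\|(T-T_0)w\|_n=O(R^{-1}\|w\|_{n+\sigma})$.

Let $\Pi^\perp$ remove the window modes. On its range, $L_0=\partial_x^2+T_0$ has a bounded inverse. Apply $W\mapsto W-L_0^{-1}\Pi^\perp LW$ a total of $A'$ times, starting from $\cos\theta_{d+1}$. We obtain

$$
W=\cos\theta_{d+1}+O(R^{-1}),\qquad\Pi^\perp LW=O(R^{-A'}).
$$

Every window mode with $\ell_{d+1}=\pm1$, other than $\pm e_{d+1}$, has order at least a fixed positive power of $R$. For the old windows this follows from (5.2). For the new one it follows from (2.1) and $r\le R^{-10}$. Since $LW=O(1)$, these modes contribute $O(R^{-A'})$. By Lemma 2.1(iii),

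$$
LW=b_{d+1}\cos\theta_{d+1}+O(R^{-A'}),\qquad b_{d+1}=\lambda'+O(R^{-\delta}). \tag{5.3}
$$

We invert the last relation and regard everything as a function of $b\in\mathbb R^{d+1}$ near $0$. In particular $\lambda'(0)=O(R^{-\delta})$.

**Step 3: the approximate solution.** Put $h^1=J\zeta[W,0]$, computed at $\mathfrak u^0$. By Lemma 2.1(i), $(W,h^1)=O(R^{C_1})$ with an absolute constant $C_1$. Let $\mathfrak u(b)=\mathfrak u^0+a(W,h^1)$. By Taylor's formula, (3.4), (5.1) and (5.3),

$$
a^{-1}\mathscr F(\mathfrak u(b),\lambda(b))=\Big(0,\sum_{i\le d+1}b_i\cos\theta_i\Big)+O\big(R^{A-A'}+R^{C_1-A'}+R^{2C_1-A}\big). \tag{5.4}
$$

We check that $\mathfrak n(\mathfrak u(0))\le\mathfrak n(\mathfrak u_d)+o(1)$ as $R\to\infty$, provided $A$ is large. Replacing $\mathfrak u_d$ by $\mathfrak u^0$ changes the old terms of $\mathfrak n$ by $O(R^{-1})$, since only the old lattice is involved. Adding $a(W,h^1)$ changes them by $a$ times a fixed power of $R$. There are three kinds of new terms.

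- *Window terms.* These are $r\partial_t^{-1}\Pi_{d+1}(\Phi_{d+1}g)$ for $g=\pi_y,n_y,\cos\theta_i$, and $r_i\partial_t^{-1}\Pi_i(\Phi_i\cos\theta_{d+1})$ for $i\le d$. Up to $O(a)$, the functions being projected are $O(1)$ and only modes of order at least a power of $R$ survive. These terms are $o(1)$.
- *The generator.* We have $\Phi_{d+1}+\sin\theta_{d+1}=\partial_{\theta_{d+1}}W+\sin\theta_{d+1}=O(R^{-1})$.
- *The family $q_{d+1}-q_{d+1}^0$.* Up to $a$ times a power of $R$, its coefficients are $r\phi_\ell(y)/(\mathrm ik_\ell(y-v_\ell))$ with $\ell_{d+1}=\pm1$. For every $n$,
$$
|\phi_\ell|+|\partial_y\phi_\ell|=O\big(|\ell|^{-n}(R^{-1}+\langle y\rangle^{-1})\big).
$$
Use Lemma 2.1(i), (5.2) and $\langle v_\ell\rangle=O(R|\ell|)$. The region $|y-v_\ell|\le2$ contributes $O(r^{-\alpha}R^{-3/4})$ to the norm $\|\cdot\|_{[1/4],1}$, and the remaining region contributes $O(rR^{1/4})$. Both are $o(1)$.

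**Step 4: the exact solution.** Take $M=R^{12}$ and $m=3d+10$. The numbers $n_*,m_*$ of Proposition 5.1 depend only on $d$ and $\delta$, not on $A$, $A'$ or $R$. Choose $A$, then $A'$, so that the error in (5.4) is $O(R^{-12m_*-1})$ and $A>C_1+d$. For $R$ large, hypotheses (a), (b) and (c) hold, and we obtain $(\mathcal S_{d+1})$.

The difference $U_{d+1}-U_d$ is the sum of an $O(R^{-1})$ function on $\mathbb T^d$ and of $a$ times a function bounded in $H^m(\mathbb T^{d+1})$. Each time derivative of the latter costs a factor $O(R)$. The same decomposition holds for $h$ and $Dh$, with $aR^{C_1}$ in place of $a$. Together with Lemma 2.1(ii), this gives the three smallness assertions for large $R$. ∎

### 5.3 Proof of Theorem 1.1

**Uniform bounds.** Let $f_d$ be given by (3.2) at level $d$. Extend $h$ and $Dh$ to $y\in\mathbb R$, and hence $V_y$. Since $|h|_\sharp+|Dh|_\sharp\le\varepsilon_*$, the function $V_y-y$ is $O(\varepsilon_*)$ in $C^{1,1}$ with respect to $(x,y)$, uniformly in $d$. Let $\mathsf y_d(\theta,v)$ be the inverse of $y\mapsto V_y(\theta)$. Then

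$$
f_d(\theta,v)=\bar f_d\big(\mathsf y_d(\theta,v)\big),
$$

where $\bar f_d$ is the profile of Lemma 2.1(iv).

Composition with a $C^{1,1}$ diffeomorphism is bounded on $W^{s',p}$. So, uniformly in $d$ and in the phases, $f_d$ is Lipschitz in $(x,v)$, comparable to $\langle v\rangle^{-4}$, and bounded in $W^{1,1}\cap W^{s',p}$. Also $f_d-\bar f_d=O(\varepsilon_*)$ in $L^p$ and in $L^1(\langle v\rangle^2)$. By interpolation and Lemma 2.1(iv),

$$
\|f_d-f_0\|_{W^{s,p}}+\|\langle v\rangle^2(f_d-f_0)\|_{L^1}\le C\big(\eta_0^\delta+\varepsilon_*^{1-s/s'}\big). \tag{5.5}
$$

**The limit.** By (3.2), the bound $|\mu|\le C$, the inequality $\partial_yV\ge\frac12$ and Proposition 5.2,

$$
\sup|f_{d+1}-f_d|\le C2^{-d}.
$$

Thus $f_d\to F$ and $U_d\to U$ uniformly, and the limits are continuous on $\mathbb T^{\mathbb N}\times\mathbb R$ and $\mathbb T^{\mathbb N}$. All $(t,x)$-derivatives of $U_d$ converge uniformly, and so does each $\partial_{\theta_i}U_d$. The bounds above and the bound $\sum_i\|\Phi_i+\sin\theta_i\|_{L^\infty}\le\varepsilon_*$ pass to the limit.

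By dominated convergence, the limit solves (1.1) with a constant ion density $\varrho_0$ in place of $1$. By (5.5), $\varrho_0$ is as close to $1$ as we wish. With $\varsigma=\varrho_0^{-1/2}$, the functions

$$
\varsigma f(\varsigma t,x,v/\varsigma),\qquad\varsigma^2\varphi(\varsigma t,x)
$$

solve (1.1) itself. This rescaling multiplies the speeds by $\varsigma$ and the amplitudes by $\varsigma^2$. Taking $\eta_0$, and then $\varepsilon_*$, small enough proves items 1–3.

**The torus.** The map $\theta\mapsto f^\theta(0)$ is continuous in $L^p$ and bounded in $W^{s',p}$. Hence it is continuous in $W^{s,p}$.

Suppose $f^\theta(0)=f^{\theta'}(0)$. The equation for the difference gives

$$
\frac d{dt}\|f^\theta-f^{\theta'}\|_{L^1}\le\|\partial_x\varphi^\theta-\partial_x\varphi^{\theta'}\|_{L^\infty}\|\partial_vf^{\theta'}\|_{L^1}\le C\|f^\theta-f^{\theta'}\|_{L^1},
$$

so the two solutions coincide for $t\geq0$. The speeds are rationally independent, so the flow $t\mapsto(-c_it)_i$ has dense forward orbits in $\mathbb T^{\mathbb N}$. Therefore $U(\theta+\cdot)=U(\theta'+\cdot)$.

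By item 3, with $\varepsilon_*<\frac12$, the Fourier coefficient of $U$ at each $e_i$ is nonzero. Hence $\theta=\theta'$. A continuous injection of a compact space is a homeomorphism onto its image, and density of orbits and almost periodicity follow.

Finally, the Bohr spectrum of each solution contains all the $c_i$. It generates a group of infinite rank, so the solution is not quasi-periodic. ∎

## Appendix A. Functional tools

### A.1 Families

For a closed set $K\subset\mathbb R$ and a Banach space $E$, the space $C^{1,1}(K;E)$ is the space of Whitney jets denoted $\mathrm{Lip}(2,K)$ in [S, Chapter VI]. There is a linear extension operator into $C^{1,1}(\mathbb R;E)$, given by a formula independent of $E$, whose norm is bounded by an absolute constant [S, Chapter VI, Theorem 4]. We apply it to $\langle y\rangle g$.

The usual tame estimates for products, compositions and inverse diffeomorphisms then hold for families, by extension and restriction. By (2.1), Lemma 2.1(i) and $\langle v_\ell\rangle\le C(1+|c|)|\ell|$,

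$$
|D^{-1}g|_n\lesssim|g|_{n+\sigma},\qquad|D^{-1}\partial_xg|_n\lesssim\|g\|_{C^{1,1}(K;H^{n+\sigma})} .
$$

The Fourier truncation $S_{\mathtt N}$ commutes with $D$ and $\partial_x$. So the norms of Section 3 satisfy the standard smoothing and interpolation inequalities. Finite dimensional components are left unchanged by $S_{\mathtt N}$.

### A.2 A Nash–Moser lemma

The following is a version of Zehnder's theorem [Z]. We include the proof because we need polynomial dependence on the constants.

**Lemma A.1.** *Let $\mathscr G$ be defined for smooth $\mathfrak v$ with $\|\mathfrak v\|_\sigma\le1/M$. Assume that there are linear maps $\mathcal R(\mathfrak v)$ such that, for all $n$,*

$$
\|\mathscr G(\mathfrak v)\|_n\le M_n(1+\|\mathfrak v\|_{n+\sigma}), \tag{A.1}
$$

$$
\|\mathrm d\mathscr G(\mathfrak v)\mathfrak w\|_0\le M\|\mathfrak w\|_\sigma,\qquad\|\mathscr G(\mathfrak v+\mathfrak w)-\mathscr G(\mathfrak v)-\mathrm d\mathscr G(\mathfrak v)\mathfrak w\|_0\le M\|\mathfrak w\|_\sigma^2, \tag{A.2}
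$$

$$
\begin{aligned}
\|\mathcal R(\mathfrak v)\mathfrak g\|_n&\le M_n\big(\|\mathfrak g\|_{n+\sigma}+(1+\|\mathfrak v\|_{n+\sigma})\|\mathfrak g\|_\sigma\big),\\
\|\mathrm d\mathscr G(\mathfrak v)\mathcal R(\mathfrak v)\mathfrak g-\mathfrak g\|_0&\le M\|\mathscr G(\mathfrak v)\|_\sigma\|\mathfrak g\|_\sigma .
\end{aligned} \tag{A.3}
$$

*There are $n_0$ and $C_\sigma$, depending only on $\sigma$ and the interpolation constants, with the following property. If $M_n\le M$ for $n\le n_0$, if $\mathtt N_0\ge C_\sigma M^8$, and if $\|\mathscr G(0)\|_0\le\mathtt N_0^{-6}$, then $\mathscr G$ has a smooth zero with $\|\mathfrak v\|_\sigma\le\mathtt N_0^{-4}$.*

*Proof.* Let $\mathtt N_{k+1}=\mathtt N_k^{4/3}$, $\mathfrak v_0=0$ and

$$
\mathfrak v_{k+1}=\mathfrak v_k-S_{\mathtt N_k}\mathcal R(\mathfrak v_k)\mathscr G(\mathfrak v_k).
$$

Put $B_k(n)=1+\|\mathfrak v_k\|_n$. We show by induction that

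$$
\|\mathscr G(\mathfrak v_k)\|_0\le\mathtt N_k^{-6},\qquad B_k(n_0)\le\mathtt N_k^{6\sigma+1},\qquad\|\mathfrak v_k\|_\sigma\le\mathtt N_0^{-4}.
$$

If $n_0$ is large, interpolation and (A.1) give $\|\mathscr G(\mathfrak v_k)\|_{2\sigma}\le\mathtt N_k^{-5}$ and $B_k(2\sigma)\le\mathtt N_k^{1/4}$. By (A.3), $\|\mathfrak v_{k+1}-\mathfrak v_k\|_\sigma\le\mathtt N_k^{-9/2}$.

The smoothing inequality, (A.1) and (A.3) give, for $n\ge2\sigma$,

$$
B_{k+1}(n)\le C_n\max_{n'\le n}M_{n'}^2\ \mathtt N_k^{2\sigma}B_k(n). \tag{A.4}
$$

This propagates the bound on $B_k(n_0)$.

The new error has three parts. The defect of the inverse is at most $M\mathtt N_k^{-10}$. The quadratic remainder is at most $M\mathtt N_k^{-9}$. The truncation error is at most $CM^3\mathtt N_k^{3\sigma-n_0}B_k(n_0)$. For $n_0$ large, their sum is at most $\mathtt N_k^{-8}=\mathtt N_{k+1}^{-6}$, which closes the induction.

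For any fixed $n$, (A.4) gives $B_k(n)=O(\mathtt N_k^{6\sigma+1})$, with an exponent independent of $n$. Interpolating with the bound on the increments shows that $\mathfrak v_k$ converges in every norm. ∎
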